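\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{A linear gap between rank and Heegaard genus\\ for hyperbolic surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $r(M)$ for the rank of the fundamental group of a compact orientable $3$-manifold $M$ and $g(M)$ for its Heegaard genus. For every odd $q \geq 1$ there are infinitely many closed hyperbolic $3$-manifolds $M$ that fiber over the circle and satisfy
\[ r(M) \leq 5001\,q, \qquad g(M) \geq 5002\,q. \]
There are also such manifolds with one cusp.
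\end{abstract}

A Heegaard splitting of genus $g$ of a closed orientable $3$-manifold $M$ yields $g$ generators of $\pi_1(M)$. Thus $r(M) \leq g(M)$, and F. Waldhausen asked whether equality always holds. M. Boileau and H. Zieschang found Seifert manifolds for which it does not \cite{BZ}. The difference $g-r$ was shown to be unbounded for graph manifolds by J. Schultens and R. Weidmann \cite{SW}, and for hyperbolic manifolds by T. Li \cite{L1}. Li's closed examples arise from attaching a handlebody by a sufficiently complicated map, and the construction provides no fibration.

For hyperbolic surface bundles the published results point toward equality. Suppose the fiber is closed of genus $h$. J. Souto proved that the rank is $2h+1$, and so equals the genus, when the monodromy is a high power of a pseudo-Anosov map \cite{So}. I. Biringer proved the same for all but finitely many bundles with given $h$ and a given lower bound on the injectivity radius \cite{Bi}. Biringer and Souto proved it for monodromies of large translation distance \cite{BiS}; see also \cite{BS}. Waldhausen's question for bundles of rank two is studied in \cite{IT}. These results leave open whether the genus of a hyperbolic bundle must stay close to its rank.

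We show that it need not. For every odd $q \geq 1$ we construct closed hyperbolic surface bundles $M$ with
\[ r(M) \leq 5001\,q, \qquad g(M) \geq 5002\,q. \]
So for mapping tori of pseudo-Anosov maps, $g-r$ is unbounded and can be a definite proportion of $r$. The proof does not use the examples of \cite{L1}.

The gap comes from planarity. We cut a link exterior along a punctured sphere, which divides each component of the link into strands. The meridians of any two strands of a component are conjugate, and we use these conjugacies to eliminate generators. In the group, the strands may be paired in any pattern. An embedded surface can only pair them by disjoint annuli, that is, by chords that do not cross. We arrange that every such pairing is wasteful, and that homology mod $2$ or mod $3$ detects the waste.

Decompositions of this kind go back to work on tunnel number by T. Kobayashi \cite{Ko}; see also \cite{LQ}. Annuli that must be cancelled in a prescribed order appear in \cite{Sc} and \cite{L2}. To control Heegaard surfaces we adapt the sweepout arguments of \cite{ST} and \cite{Jo}. These need a gluing of large distance, so we must also find such gluings that preserve a fibration.

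Section 2 describes the link and bounds the rank. Section 3 produces the gluings. Section 4 bounds the genus. Section 5 obtains the Main Theorem by Dehn filling.

\section{Preliminaries}

All manifolds are orientable. A Heegaard splitting of a manifold with boundary may distribute the boundary components between its two compression bodies in any way.

Let $R$ be a sphere with at least six holes. A simple closed curve in $R$ is \underline{essential} if it is neither trivial nor peripheral. We write $d$ for distance in the curve complex of $R$. Two essential curves \underline{cross} if they cannot be isotoped apart. If $x$ and $y$ cross $\gamma$, then $d_\gamma(x,y)$ is the distance between their projections to the annulus about $\gamma$. It satisfies the triangle inequality.

\begin{thm} \label{thm:cc} \rm{(\cite{MM1}, \cite{MM2}, \cite{Be})} \it
The orbits of a pseudo-Anosov map in the curve complex are unbounded. Moreover there is a constant $B$ with the following properties, for all $x,y$ crossing $\gamma$.
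\begin{enumerate}
\item If $x$ and $y$ do not cross, then $d_\gamma(x,y) \leq B$. If $\tau$ is a Dehn twist about $\gamma$, then $d_\gamma(x,\tau^m x) \geq |m|-B$.
\item If $d_\gamma(x,y) > B$, then $d_y(x,\gamma) \leq B$.
\item If $d_\gamma(x,y) > B$, then every geodesic from $x$ to $y$ has a vertex that does not cross $\gamma$.
\end{enumerate}
\end{thm}

\begin{lem} \label{lem:product} \rm{(See \cite[Lemma 3.5]{L1}.)} \it
A connected incompressible surface in $R \times I$ with boundary in $\partial R \times I$ is either isotopic to $R \times \{point\}$ or an annulus parallel into $\partial R \times I$.
\end{lem}

The next result is D. Futer and J. Purcell's form of a theorem of Y. Moriah and H. Rubinstein. The minimax theorem on which it rests is proved in \cite{KLS}.

\begin{thm} \label{thm:FP} \rm{(\cite[Theorem 1.1]{FP})} \it
Let $X$ be a cusped hyperbolic $3$-manifold. Choose disjoint horospherical neighborhoods of some of its cusps and a slope $\sigma_i$ on each. Suppose each $\sigma_i$ has length greater than $2\pi(2g-1)$, and each slope meeting $\sigma_i$ once has length greater than $6(2g-3)$. Then every Heegaard surface of genus $g \geq 1$ of the filled manifold is isotopic to a Heegaard surface of $X$.
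\end{thm}

\section{The link and its generators}

Fix an odd $q \geq 1$ and set $n = 5000$ and $N = nq$. Take
\[ S^3 = \{(z,w) \in \mathbb{C}^2 : |z|^{2N} + |w|^{2q} = 1\}, \qquad K = \{z^N = w^q\}. \]
The torus link $K$ has $q$ components. On its complement let $\theta = \arg(z^N - w^q)$. The flow $\phi_t(z,w) = (e^{it/N}z, e^{it/q}w)$ increases $\theta$ at unit speed. Remove from $S^3$ a thin neighborhood $\{|z^N-w^q| < \epsilon\}$ of $K$. It is invariant under the flow.

The sphere $\{\mathrm{Im}\, w = 0\}$ becomes a sphere $R$ with $2N$ holes. It separates the balls $B_0 = \{\mathrm{Im}\, w \geq 0\}$ and $B_1 = \{\mathrm{Im}\, w \leq 0\}$, and cuts each component of $K$ into $2n$ \underline{strands}. Number these consecutively by $j = -n, \dots, n-1$, with the even strands in $B_0$. All components are treated alike, so we omit the component from the notation. The boundary annulus around strand $j$ is its \underline{tube}. The core of the tube, oriented so that $\theta$ increases, is the meridian $m_j$.

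\begin{defn}
Strand $j$ is \underline{plain} if $j<0$ and \underline{marked} if $j \geq 0$. The plain strands $a_i = 50-100i$, for $1 \leq i \leq 50$, are \underline{central}. For even $j \geq 2$, set $f(j) = a_i$ if $100(i-1) \leq j < 100i$.
\end{defn}

We order the even strands of a component as follows. Strand $0$ is first. Then comes $a_1$ followed by the strands $j$ with $f(j) = a_1$, then $a_2$ followed by those with $f(j) = a_2$, and so on. The remaining plain strands are last. The odd strands are ordered in any way with strand $1$ first. Taking the components one after another gives an order $\prec$ on the strands in each ball.

Consider the hemisphere $D = R \cap \{w>0\}$. The radial segments from $z=0$ toward its $N$ holes lie in the level $\theta = \pi$. End each segment on a small circle around its hole, along which $\theta$ increases by $2\pi$. We call the segment a \underline{stem}, and its union with the circle a \underline{petal}. Each strand of $B_0$ has one end in $D$, so it has a petal, which represents its meridian. The flow embeds $D \times [0,1]$ in $B_0$, and in these coordinates
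\[ \theta(x,t) = \theta(x)+t. \]
The map $\phi_{q\pi}$ carries this picture to $B_1$.

\begin{cons} \label{cons:link}
Assign to the strands of each ball disjoint intervals in $(0,1)$, increasing with $\prec$. For each $j \geq 2$ we place a knot $c_j$ at the heights assigned to $j$. It is the union of two arcs. The first rises steadily while its projection to $D$ runs inward along stem $j$, then around the petals according to the word
\[ m_0\, m_{f(j)}^2 \quad (j \text{ even}), \qquad m_1 \quad (j \text{ odd}), \]
and then outward along stem $j$. The second descends to the starting point while running once around the circle of petal $j$.
\end{cons}

The function $\theta$ increases along the first arc. Along the second it gains $2\pi$ from the circle and loses less than $1$ from the descent, so we may assume it increases there too.

Remove thin neighborhoods of the $c_j$ and call the resulting link exterior $X$. Then $\theta$ is a submersion on $X$ and on $\partial X$. Set $V = X \cap B_0$ and $W = X \cap B_1$. For a homeomorphism $\psi$ of $R$ that fixes $\partial R$ pointwise, let $X_\psi$ be the result of gluing $W$ to $V$ by $\psi$. It is again the exterior of a link in $S^3$. The cyclic order of the tubes is unchanged, and we keep the names $K$ and $c_j$.

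Let $\mu_j$ and $\lambda_j$ be the meridian and preferred longitude of $c_j$. The knots $c_j$ lie at different heights, so no two of them link. Hence $H_1(V)$ and $H_1(W)$ are freely generated by the classes $m_j$ and $\mu_j$ that they contain, and
\begin{equation} \label{eq:long}
\lambda_j = m_j + m_0 + 2m_{f(j)} \quad (j \text{ even}), \qquad \lambda_j = m_j + m_1 \quad (j \text{ odd}).
\end{equation}

If strand $j$ is plain and not central, then no knot runs over its petal. The radial arc from its hole to the equator $\{w=0\}$ therefore sweeps out, under the flow, a disk missing all the knots. The boundary of this \underline{bridge disk} consists of a spanning arc of the tube and an arc in $R$.

\begin{lem} \label{lem:basis}
Each of $V$ and $W$ is a compression body whose negative boundary consists of the tori around its knots $c_j$. If these tori are filled in any way, the resulting handlebody has a basis $\{x_j\}$ for its fundamental group, indexed by its strands, such that:
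\begin{enumerate}
\item $m_j$ is conjugate to $x_j$ whenever $j$ is plain;
\item every $m_j$ is conjugate into $\langle x_i : i \preceq j \rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D_j$ be a regular neighborhood of the petals $i \preceq j$, chosen so that these surfaces are nested. Let $H_j$ be the part of $D_j \times [0,1]$ up to the top of the interval assigned to $j$. It contains the knots $c_i$ with $i \preceq j$ and misses the others. The copy of petal $j$ in its top is homotopic to $m_j$ in the complement of all the knots. The last $H_j$ differs by a collar from the exterior of the strands in the ball.

Up to a collar, $H_j$ is obtained from its predecessor by attaching one $1$-handle, which follows the circle of petal $j$. If there is no knot $c_j$, let $x_j$ be this petal.

Otherwise the descending arc of $c_j$ is the core of the handle. The rising arc is monotone in a product, so a level preserving isotopy straightens it. It is thus parallel into the top and sides of the product by a disk missing the bottom. So $c_j$ is isotopic, away from the predecessor, to a curve in $\partial H_j$ that meets the cocore of the handle once. A neighborhood of this curve and the cocore is a solid torus with core $c_j$, and $H_j$ is the boundary connected sum of this solid torus with the predecessor. Removing $c_j$ turns the summand into $T^2 \times I$. Filling turns it into a solid torus again, and we let $x_j$ be its core.
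\end{proof}

\begin{prop} \label{prop:rank}
Let $M$ be obtained from any $X_\psi$ by filling the tori around all the $c_j$, and possibly other boundary tori. Then $r(M) \leq N+q$.
\end{prop}

\begin{proof}
Filling does not raise the rank, so we may leave the tori around $K$ unfilled. Let $\hat V$ and $\hat W$ be the filled handlebodies. On each torus around $K$ choose a curve $\ell$ that crosses every tube once. For each even $j$, join a base point to $\ell \cap (\text{tube } j)$ by a path in $\hat V$. Choose these paths so that the conclusions of Lemma \ref{lem:basis} hold for the based meridians without conjugation.

For even $j \leq k$ on one component, let $s_{jk}$ be the based loop that follows $\ell$ from tube $j$ to tube $k$ through increasing indices. Then
\[ m_j = s_{jk}\, m_k\, s_{jk}^{-1}, \qquad s_{jk}s_{kl} = s_{jl}. \]
The boundary of $\hat W$ is the union of $R$ and the odd tubes, and it carries $\pi_1(\hat W)$. So $\pi_1(M)$ is generated by $\pi_1(\hat V)$, the loops $s_{jk}$, and one further loop for each component, crossing tube $n-1$. The bridge disks of the odd plain strands show that $s_{j0}$ lies in the image of $\pi_1(\hat V)$ for all even $j<0$.

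On each component choose a bijection $\rho$ from the even plain strands to the even marked strands, with $\rho(a_1) = 0$ and $\rho(a_i) = -a_{i-1}$ for $i>1$. Then $\rho(j) \prec j$ for all $j$. Let $\Gamma$ be the subgroup generated by the following $n+1$ elements for each component: the $x_k$ with $k$ even and marked, the $s_{j\rho(j)}$ with $j$ even and plain, and the further loop.

For plain $j$ we have $x_j = s_{j\rho(j)}\, m_{\rho(j)}\, s_{j\rho(j)}^{-1}$, and $m_{\rho(j)}$ is a word in earlier basis elements. By induction along $\prec$, the group $\Gamma$ contains the image of $\pi_1(\hat V)$. It therefore contains each $s_{j0}$ and each $s_{0\rho(j)} = s_{j0}^{-1}s_{j\rho(j)}$. As $\rho$ is onto, it contains every $s_{jk}$. Thus $\Gamma = \pi_1(M)$.
\end{proof}

\section{Which gluings fiber?}

The map $(z,w) \mapsto (\zeta,\upsilon) = (z^N,w^q)$ takes $\{\mathrm{Im}\, w = 0\}$ onto the unit sphere in $\mathbb{C} \times \R$. Topologically it is an $N$-fold cyclic cover branched at the two \underline{poles} $z=0$. Downstairs, the levels of $\arg(\zeta-\upsilon)$ are the half great circles joining the punctures $\pm(1,1)/\sqrt{2}$. The map is a local diffeomorphism away from the poles and the equator, and $\theta = \arg z^N$ on the equator. So the poles are the only critical points of $\theta|_R$. The flow points into $B_0$ at the north pole $w=1$.

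Define curves in $R$ by
\[ \alpha = \{w = 0\}, \qquad \beta = \{w^q = 2\,\mathrm{Re}\, z^N\}. \]
Each is the preimage of a great circle that misses the punctures and separates the poles. So each is connected, and $\theta$ is monotone of degree $N$ along it. After a small isotopy of $\beta$, the derivative of $\theta$ along each curve is nowhere zero.

The two great circles bound four lunes, each containing one pole or one puncture. Hence $\alpha \cup \beta$ cuts $R$ into two $2N$-gons and $2N$ bigons with one hole each. In particular $\alpha$ and $\beta$ are in minimal position and fill $R$.

The following lemma is in the spirit of J. Stallings' theorem that homogeneous braids fiber \cite{St}.

\begin{lem} \label{lem:fiber}
There are Dehn twists $\tau_\alpha$ and $\tau_\beta$ about $\alpha$ and $\beta$, each either left or right handed, such that $X_\psi$ fibers over the circle whenever $\psi$ is a product of positive powers of them.
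\end{lem}

\begin{proof}
Take a collar $R \times [-1,1]$ whose second coordinate $s$ increases toward $B_0$. Since $\theta|_R$ has no critical point near $\alpha \cup \beta \cup \partial R$, we may arrange that $\theta(x,s) = \theta(x)$ there. If the collar is thin, all critical points of the functions $\theta(\cdot,s)$ are close to the poles, and $\partial\theta/\partial s > 0$ at those near the north pole.

Let $\gamma$ be $\alpha$ or $\beta$. Give a thin annulus about $\gamma$ coordinates $(u,v) \in \R/\Z \times [0,1]$ such that $\theta = 2\pi N u$ and the side $v=1$ faces the north pole. Let $h \colon R \to [0,1]$ be smooth, equal to $1$ on the side of the annulus containing the north pole, equal to $0$ on the other side, and a function of $v$ on the annulus. Then $\tau(u,v) = (u+h(v),v)$ is a Dehn twist, and $\theta \circ \tau = \theta + 2\pi N h$ modulo $2\pi$.

On a slab $R \times [s_1,s_2]$ replace $\theta$ by
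\[ \theta'(x,s) = \theta(x,s) + 2\pi N\, \sigma(s)\, h(x), \]
where $\sigma$ is nondecreasing, $0$ near $s_1$ and $1$ near $s_2$. This is still a submersion. Over the annulus, $\partial\theta'/\partial u = 2\pi N$. On the side where $h=0$ nothing has changed. On the side where $h=1$, the critical points of $\theta'(\cdot,s)$ are those of $\theta(\cdot,s)$ near the north pole, and there $\partial\theta'/\partial s \geq \partial\theta/\partial s > 0$. The restriction to the boundary is also a submersion.

Near $s_2$ we have $\theta' = \theta \circ (\tau \times \mathrm{id})$. So $\theta'$ and $\theta$ fit together after we cut along $R \times \{s_2\}$ and reglue by $\tau$. This may be done in any number of disjoint slabs, with either curve in each, and the resulting submersion is a fibration.
\end{proof}

Let $\D_V$ and $\D_W$ be the sets of essential curves in $R$ that bound disks in $V$ and in $W$. They are nonempty, since the frontier of a neighborhood of a tube and its bridge disk is such a disk. Define
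\[ d(\psi) = d(\D_V, \psi(\D_W)). \]
The next argument is modelled on the treatment of annuli in \cite{MS}.

\begin{lem} \label{lem:bounded}
Every curve in $\D_V \cup \D_W$ crosses $\alpha$, and $d_\alpha(x,\beta)$ is bounded as $x$ ranges over this set.
\end{lem}

\begin{proof}
We treat $V$. Each side of $\alpha$ is $\pi_1$-injective in the exterior of the strands in $B_0$, and hence in $V$. This gives the first statement.

Choose $x_0 \in \D_V$ meeting $\alpha$ in as few points as possible. Suppose $x \in \D_V$ and $d_\alpha(x,x_0)$ is very large. Then $x$ and $x_0$ can be put in minimal position so that, in an annulus $\alpha \times [0,1]$ which both meet minimally, the arcs of $x_0$ are vertical and those of $x$ are straight and wind around at least three times.

An outermost arc argument for the two disks gives a subarc $\omega$ of $x$ that meets $x_0$ only in its endpoints, such that the two curves formed by $\omega$ and an arc of $x_0$ bound disks in $V$. These curves are nontrivial by minimal position, and they are not peripheral because $m_j \neq 0$ in $H_1(V)$. So both lie in $\D_V$.

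The arc $\omega$ meets the annulus in at most two arcs, each of height at most $1/3$. It therefore misses some circle $\alpha \times \{v\}$. The two new curves share out the points of $x_0$ on this circle, and each receives at least one. This contradicts the choice of $x_0$. Hence $d_\alpha(x,x_0)$ is bounded, and so is $d_\alpha(x,\beta)$.
\end{proof}

\begin{prop} \label{prop:distance}
There are maps $\psi$ with $X_\psi$ fibered and $d(\psi)$ arbitrarily large.
\end{prop}

\begin{proof}
For $m,k \geq 1$ set $\varphi = \tau_\alpha^m \tau_\beta^m$ and $\psi = \varphi^k \tau_\alpha^m$. Then $X_\psi$ fibers by Lemma \ref{lem:fiber}. In W. Thurston's construction \cite{Th} the map $\varphi$ has trace $2 \pm (2Nm)^2$, so it is pseudo-Anosov.

Take $x \in \D_V$ and $y \in \psi(\D_W)$. Define curves $\gamma_{-1}, \dots, \gamma_{2k+1}$ by $\gamma_{-1} = x$ and $\gamma_{2k+1} = y$, and in between by
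\[ \gamma_{2i} = \varphi^i(\alpha), \qquad \gamma_{2i-1} = \varphi^i(\beta). \]
Consecutive curves cross. For $0 \leq i \leq 2k$, the number $d_{\gamma_i}(\gamma_{i-1},\gamma_{i+1})$ is one of
\[ d_\alpha(x,\tau_\alpha^m\beta), \quad d_\beta(\alpha,\tau_\beta^m\alpha), \quad d_\alpha(\beta,\tau_\alpha^m\beta), \quad d_\alpha(\beta,\tau_\alpha^m\psi^{-1}y). \]
By Lemma \ref{lem:bounded} and Theorem \ref{thm:cc}(1) we can fix $m$, independently of $k$, $x$ and $y$, so that all of these exceed $3B$.

We claim that $x$ crosses $\gamma_i$ and $d_{\gamma_i}(x,\gamma_{i-1}) \leq B$ for $0 \leq i \leq 2k$. This is clear for $i=0$. If it holds for $i$, then $d_{\gamma_i}(x,\gamma_{i+1}) > 2B$, and parts (1) and (2) of Theorem \ref{thm:cc} give it for $i+1$. In the same way $d_{\gamma_i}(y,\gamma_{i+1}) \leq B$. Hence $d_{\gamma_i}(x,y) > B$.

By Theorem \ref{thm:cc}(3), a geodesic from $x$ to $y$ passes within distance $1$ of both $\gamma_0$ and $\gamma_{2k}$. So $d(\psi) \geq d(\alpha,\varphi^k\alpha)-2$, which is unbounded in $k$.
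\end{proof}

\section{How small can the genus be?}

Set $G = N+2q$. Throughout this section $X_\psi$ is fibered and $d(\psi) > 6G+8$. Being fibered, $X_\psi$ is irreducible. We regard $R$ as a surface in $X_\psi$ and write $\D_W$ for $\psi(\D_W)$. Thicken $R$ to a product $R \times [0,1]$ with levels $R_t$ and with $V$ on the side of $R_0$.

\begin{defn}
Let $S$ be a closed surface in the interior of $X_\psi$. A level $R_t$ is \underline{clear} for $S$ if it is transverse to $S$ and no curve of $S \cap R_t$ is essential in $R$. Exactly one component of $R_t - S$ then contains essential curves. We call it the \underline{main part} of $R_t$.
\end{defn}

\begin{lem} \label{lem:clear}
Let $S$ be closed and connected, of genus at most $G$. Suppose that $t|_S$ has finitely many critical points, at most two on each level, and each nondegenerate or of birth-death type. Suppose also that $S$ misses a curve of $\D_V$ in $R_0$ and a curve of $\D_W$ in $R_1$. Then some level is clear for $S$.
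\end{lem}

\begin{proof}
Suppose not. Choose regular values $t_0 < \dots < t_l$, with $t_0$ near $0$, with $t_l$ near $1$, and with at most one critical value between neighbors. Let $C_i$ be the nonempty set of vertices of the curve complex represented in $S \cap R_{t_i}$.

Any member of $C_i$ is within distance $2$ of any member of $C_{i+1}$. Indeed, either they are disjoint, or both lie near one connected graph in $R$ with at most two vertices of valence four. Such a graph has at most four complementary regions. One of them contains two holes, and so contains an essential curve.

Call $i$ a $V$-index if $i=0$ or $C_i$ meets $\D_V$. Call it a $W$-index if $i=l$ or $C_i$ meets $\D_W$. All of $C_i$ is then within distance $1$ of the corresponding disk set. Choose a $V$-index and a $W$-index with no index of either kind strictly between them. Since $d(\psi)>4$, the indices strictly between them form a nonempty interval $[a,b]$.

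For $a \leq i \leq b$, a curve of $S \cap R_{t_i}$ that is trivial in $S$ is trivial in $R$. Otherwise, take one that is nontrivial in $R$ and innermost in $S$ with this property. After disk swaps it bounds a disk on one side of $R_{t_i}$. It is not peripheral, so it belongs to $\D_V$ or $\D_W$, contrary to the choice of $[a,b]$.

Now consider all curves on the levels $t_a, \dots, t_b$ that are nontrivial in $S$. They form at most $3G$ parallel families in $S$. Two adjacent members of a family cobound an annulus in $S$. Delete from it the disks bounded by the other curves on these levels. What remains is a connected planar surface, and its extra boundary curves are trivial in $R$. If it lies in $R \times [t_a,t_b]$, the two members are homotopic in $R$. If not, both lie in $R_{t_a}$ or both lie in $R_{t_b}$.

It follows that $C_a \cup \dots \cup C_b$ has at most $3G$ vertices outside $C_a \cup C_b$. Hence $d(C_a,C_b) \leq 2(3G+1)$. Each member of $C_a$ is within distance $3$ of one disk set, and each member of $C_b$ is within distance $3$ of the other. So $d(\psi) \leq 6G+8$, a contradiction.
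\end{proof}

Let $U$ be a collar of the $q$ tori around $K$, meeting $R$ in a collar of $\partial R$. Let $R'$ be the closure of $R-U$. We identify the two sides of $R'$ in the closure of $X_\psi - U$ with $V$ and $W$.

\begin{lem} \label{lem:push}
Let $F$ be a surface disjoint from the interior of $R'$. Suppose each component is either an incompressible torus missing $R'$, or an annulus that is bounded by components of $\partial R'$ and starts into $U$ at both ends. Then, after an isotopy fixing $R'$, each component lies in $U$ or is parallel to the torus around some $c_j$.
\end{lem}

\begin{proof}
Minimize the intersection of $F$ with the tubes. By irreducibility it consists of core curves, and these are nontrivial in $F$. An incompressible torus in $V$ or $W$ is parallel to the torus around some $c_j$, by Lemma \ref{lem:basis}.

Any other piece of $F$ in $V$ is an incompressible annulus with boundary in the tubes. The $m_j$ are independent in $H_1(V)$, so both ends lie in one tube, say tube $j$. The piece and an annulus in this tube form a torus, which cuts off a region $Q$ missing $R'$. By (\ref{eq:long}), $m_j$ is not in the span of any pair $\mu_i, \lambda_i$. So the torus is compressible in $V$. As $Q$ is irreducible and $\pi_1$-injective in $V$, it is a solid torus. Since $m_j$ is indivisible in $H_1(V)$, the piece is parallel into the tube across $Q$. An innermost such piece can be pushed into $U$, contrary to minimality. The same argument applies in $W$.
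\end{proof}

\begin{prop} \label{prop:hyp}
$X_\psi$ is hyperbolic.
\end{prop}

\begin{proof}
Let $T$ be an incompressible torus. Isotope it off one compressing disk for $R_0$ and one for $R_1$, and put it in general position. Lemma \ref{lem:clear} gives a clear level, which we take as $R$. After removing trivial curves of intersection we may assume that $T$ misses $R'$. By Lemma \ref{lem:push}, $T$ is boundary parallel. An atoroidal Seifert manifold has at most three boundary tori, so $X_\psi$ is not Seifert. Thurston's hyperbolization theorem applies.
\end{proof}

Let $Y = \hat V \cup \hat W$ be obtained from $X_\psi$ by filling the torus around each $c_j$ along $6\mu_j + \lambda_j$. We use $Y$ only to compute homology. By (\ref{eq:long}), the following relations hold in the first homology of $\hat V$ and $\hat W$, for $j \geq 2$:
\begin{align}
m_j &= m_0 \ \ (j \text{ even}), \qquad m_j = m_1 \ \ (j \text{ odd}) && \text{over } \F_2, \label{eq:two} \\
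m_j - m_{f(j)} &= -m_0 \ \ (j \text{ even}) && \text{over } \F_3. \label{eq:three}
\end{align}

\begin{defn}
Divide the boundary of a disk into $2n$ sides, labelled in order by the strands of one component of $K$. A \underline{diagram} is a set of $n$ disjoint chords joining the $2n$ division points in pairs. For a field $\F$, let $Z(\F)$ be the space of vectors $(y_j) \in \F^{2n}$ whose entries sum to zero over the sides of each face and which satisfy $\sum y_j m_j = 0$ in $H_1(\hat V;\F) \oplus H_1(\hat W;\F)$.
\end{defn}

\begin{lem} \label{lem:count}
For every diagram, $\dim Z(\F_2) + \dim Z(\F_3) \geq 24$.
\end{lem}

\begin{proof}
There are $n+1$ faces and $n$ marked sides. The sides of a face all have the same parity. Let $n-e$ be the number of faces that have a marked side. Then $e+1$ faces have none. By (\ref{eq:two}), the difference of two marked sides of one face lies in $Z(\F_2)$. So $\dim Z(\F_2) \geq e$, and we may assume $e \leq 23$.

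If two sides $a<j$ belong to one face, then the $j-a$ division points between them are paired with each other. Their chords cut off $(j-a)/2$ other faces, all of whose sides lie strictly between $a$ and $j$. If $a$ and $j$ were both central, this would give at least $50$ faces with no marked side. So the $50$ central sides lie in different faces, and at least $50-(e+1) \geq 26$ of them share a face with a marked side.

Let $a$ be such a central side and $j$ a marked side of its face. There are exactly $j$ marked sides strictly between them. Each of the $(j-a)/2$ faces cut off accounts for at most one of these without contributing to $e$, and all but at most $e+1$ of these faces contain one. Thus
\[ \frac{j-a}{2} - (e+1) \;\leq\; j \;\leq\; \frac{j-a}{2} + e. \]
Therefore $|j+a| \leq 2e+2 \leq 48$. Since $j$ is even, this means that $j \geq 2$ and $f(j) = a$.

By (\ref{eq:three}), the difference of the sides $j$ and $a$ represents $-m_0$ over $\F_3$. We have found $26$ such vectors, supported on different faces. Their differences span a subspace of $Z(\F_3)$ of dimension $25$.
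\end{proof}

\begin{prop} \label{prop:genus}
Every Heegaard surface of $X_\psi$ has genus at least $G$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a Heegaard surface of genus $g \leq G$. All Betti numbers below are taken over $\F$, which is $\F_2$ or $\F_3$.

\vspace{2mm}
\noindent Step 1: $\Sigma$ can be placed so that it separates the main parts of two clear levels.

Let $\Sigma_s$, $0 \leq s \leq 1$, be a sweepout by parallel copies of $\Sigma$. Take two parallel compressing disks for $R_0$ and two for $R_1$. By an ambient isotopy, shrink them into four small balls, placed so that no $\Sigma_s$ meets both disks of a pair. Make the two spines transverse to $R_{1/2}$, and let $\Sigma_0$ and $\Sigma_1$ bound thin neighborhoods of them. After a generic perturbation, every $\Sigma_s$ satisfies the hypotheses of Lemma \ref{lem:clear}.

Label $s$ by a side of $\Sigma_s$ if that side contains the main part of a clear level. Each label is an open condition, and every $s$ has a label. The level $R_{1/2}$ gives opposite labels to $0$ and $1$. So some $s$ has both labels. We take $\Sigma = \Sigma_s$ and let $P$ be the product between the two clear levels.

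\vspace{2mm}
\noindent Step 2: Surgery turns $\Sigma$ into a surface containing $R'$.

For a closed surface $S \subset X_\psi$, set
\[ \kappa(S) = b_2(Y-S) - \tfrac{1}{2}\chi(S). \]
Since $\Sigma$ is also a Heegaard surface of $Y$, which has $q$ boundary tori, $\kappa(\Sigma) = q+g-1$. A surgery on $S$ along a disk raises $\chi(S)$ by $2$. It changes $Y-S$ by cutting along a disk and attaching a $2$-handle, and so raises $b_2$ by at most $1$. Deleting a sphere from $S$ lowers $\chi(S)$ by $2$ and $b_2(Y-S)$ by $1$. Neither operation increases $\kappa$.

Surger $\Sigma$ to remove its trivial curves on the two clear levels. Then compress it as far as possible inside $P$, and delete all spheres. The resulting surface $S$ still separates the two main parts. Moreover $S \cap P$ is incompressible and its boundary is peripheral in $R$. Regard collars of $\partial R$ in the two levels as part of the vertical boundary of $P$ and apply Lemma \ref{lem:product}. Boundary parallel annuli cannot separate the main parts, so some component is horizontal.

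After an isotopy, $S$ contains $R'$ and continues from $\partial R'$ into $U$. Let $S_0$ be the closure of $S-R'$. It has no sphere or disk components. Since $\chi(R') = 2-2N$, we obtain
\begin{equation} \label{eq:kappa}
b_2(Y-S) + \tfrac{1}{2}|\chi(S_0)| \leq g-N+q.
\end{equation}

\vspace{2mm}
\noindent Step 3: We discard the components of $S_0$ that are not annuli.

Let $F$ be the union of the annuli in $S_0$ and let $S_1$ be the interior of the rest. Set $Y_1 = Y-(R' \cup F)$, so that $Y_1 - S_1 = Y-S$. As $H_3(Y_1)=0$, there is an exact Mayer--Vietoris sequence
\[ 0 \to H_2(S_1) \to H_2(Y-S) \to H_2(Y_1) \to H_1(S_1). \]
It shows that $S_1$ has at most $b_2(Y-S)$ torus components. Every other component has negative Euler characteristic. Hence $b_0(S_1) \leq b_2(Y-S) + |\chi(S_0)|$. Using the sequence again, and then (\ref{eq:kappa}),
\begin{equation} \label{eq:upper}
\begin{split}
b_2(Y_1) &\leq b_2(Y-S) + b_0(S_1) - \chi(S_1) \\
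&\leq 2b_2(Y-S) + 2|\chi(S_0)| \;\leq\; 4(g-N+q).
\end{split}
\end{equation}

\vspace{2mm}
\noindent Step 4: The annuli determine diagrams.

By Lemma \ref{lem:push} we may assume $F \subset U$. This does not change the homeomorphism type of $Y_1$. Write each component of $U$ as $A \times S^1$, where $A$ is an annulus and $S^1$ is the meridian. After a further isotopy, $F$ consists of products of disjoint arcs in $A$ with $S^1$. The arcs end at some of the $2n$ points that $\partial R'$ marks on the outer boundary of $A$.

The curves of $\partial R'$, with the boundary orientation, alternate in direction along each torus. Since $S$ is orientable, each arc has an even number of the points on either side. Cap off the inner boundary of $A$. The arcs can then be completed to a diagram.

The space $Y_1$ is the union of $\hat V - R'$, $\hat W - R'$ and $U-(F \cup R')$, glued along the open tubes. So $H_2(Y_1)$ maps onto the kernel of
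\[ H_1(\text{tubes}) \to H_1(\hat V) \oplus H_1(\hat W) \oplus H_1(U-F). \]
Tubes belonging to one face of a diagram have homologous cores in $U-F$. The kernel therefore contains the direct sum of the spaces $Z(\F)$ of the $q$ diagrams.

The diagrams do not depend on $\F$. Adding (\ref{eq:upper}) for the two fields and applying Lemma \ref{lem:count} gives
\[ 24q \leq 8(g-N+q). \]
Thus $g \geq N+2q = G$.
\end{proof}

\section{Filling the cusps}

It remains to find fillings that keep both the fibration and the bound on the genus.

\begin{thm} \label{thm:main}
(The Main Theorem) For every odd $q \geq 1$ there are infinitely many closed orientable hyperbolic $3$-manifolds $M$ that fiber over the circle and satisfy
\[ r(M) \leq 5001\,q, \qquad g(M) \geq 5002\,q. \]
There are also infinitely many such manifolds with exactly one cusp.
\end{thm}

\begin{proof}
By Proposition \ref{prop:distance}, choose $\psi$ with $X_\psi$ fibered and $d(\psi) > 6G+8$. By Proposition \ref{prop:hyp}, $X_\psi$ is hyperbolic. Fix disjoint cusp neighborhoods.

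Let $\Omega \subset H^1(X_\psi;\R)$ be the set of classes of closed $1$-forms that are nonsingular on $X_\psi$ and on its boundary. It is open and nonempty. A rational class in $\Omega$ defines a fibration \cite{Ti}. Its fibers meet each boundary torus in the slope on which the class vanishes, and filling along these slopes extends the fibration.

Each $c_j$ has linking number $\pm 4$ or $\pm 2$ with its component of $K$. This is unaffected by $\psi$, because $c_j$ bounds a surface in its ball. So every component of the link has nonzero linking number with another. It follows that $H^1(X_\psi;\R) \to H^1(T;\R)$ is onto for every boundary torus $T$. The classes that vanish on some slope thus form a countable union of proper subspaces. Choose $\xi \in \Omega$ outside this union, and rational classes $\xi_i \in \Omega$ converging to $\xi$.

On each $T$, the slopes $\sigma_i$ on which $\xi_i$ vanishes converge to an irrational direction. So their lengths tend to infinity. A fixed slope $\lambda$ can have intersection number one with only finitely many $\sigma_i$, since infinitely many would converge to the direction of $\lambda$. So the length of the shortest slope meeting $\sigma_i$ once also tends to infinity.

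Let $M_i$ be obtained by filling along these slopes, either on all boundary tori or on all but one torus around $K$. Then $M_i$ fibers. By Thurston's Dehn surgery theorem, $M_i$ is hyperbolic for large $i$ and contains a geodesic whose length tends to $0$. So infinitely many of the $M_i$ are distinct.

For large $i$, Theorem \ref{thm:FP} applies to every genus up to $G$. Proposition \ref{prop:genus} then gives
\[ g(M_i) \geq N+2q = 5002\,q, \]
while Proposition \ref{prop:rank} gives $r(M_i) \leq N+q = 5001\,q$.
\end{proof}

\begin{rem}
The two estimates differ because of the strands $a_i$. The proof of Proposition \ref{prop:rank} pairs $a_i$ with a marked strand whose meridian does not involve $m_{a_i}$. Lemma \ref{lem:count} shows that an economical diagram must instead pair many of the $a_i$ with strands close to $-a_i$, and the meridians of these strands do involve $m_{a_i}$.
\end{rem}

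\begin{rem}
The constants were chosen to keep the count short. The argument does not determine the supremum of $g/r$ over hyperbolic bundles, and it gives no upper bound on the genus of the fibers. Nor does it decide whether rank and genus agree for non-Haken manifolds.
\end{rem}

\end{document}
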